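\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\nA}{\mathfrak{A}}
\newcommand{\nB}{\mathfrak{B}}
\newcommand{\Mod}[1]{\mathcal{M}_{#1}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\irr}{\operatorname{Irr}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Vect}{\operatorname{Vec}}
\newcommand{\dep}{\operatorname{depth}}
\newcommand{\gen}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
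\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{ThmI}{Theorem I}
\newtheorem*{ThmII}{Theorem II}
\newtheorem*{ThmIII}{Theorem III}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newenvironment{enumeri}
{\begin{enumerate}[label={\rm(\roman*)}, leftmargin=24pt, labelsep=4pt]}
{\end{enumerate}}

\title{Finiteness of Generalized Symmetries of Bounded Index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a condensable algebra of dimension $n$ in a unitary braided tensor
category. We prove an analog of Cayley's theorem for $A$. Every simple summand of
a tensor power of $A$ occurs in $A^{\otimes k}$ for some $k\le n-1$, and the
category generated by $A$ has global dimension at most $(en)^n$. This dimension
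divides $n!$ when $n$ is an integer. It follows that, over all unitary braided
tensor categories together, there are only finitely many condensable algebras of
bounded dimension. In particular, the Jones indices of inclusions of conformal
nets form a closed discrete set, and finitely many standard invariants occur at
each index. For rational VOAs $U\subset A$ with unitary module categories, we
show that $U$ is obtained from $A$ by a fusion action followed by a
group-subgroup orbifold, where the fusion category and the groups belong to a
finite list depending only on the index.
\end{abstract}

\maketitle

\section{Introduction}

Guided by the Galois theory of orbifolds, we ask in this paper how many
generalized symmetries of a given size there can be.

Let $G$ be a finite automorphism group of a simple vertex operator algebra (VOA)
$W$ and let $H$ be a subgroup of index $n$. The inclusion $W^G\subset W^H$ is
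governed by the permutation action of $G$ on $G/H$ \cite{DLM, DM}, which we may
assume to be faithful. Three elementary facts keep such inclusions under control.
First, every irreducible $G$-module occurs in the $(n-1)$-st tensor power of the
permutation module $\BC^n$. Second, the order of $G$ divides $n!$. Third, there
are only finitely many pairs $(G,H)$ for each $n$. None of these facts depends
on $W$.

A general inclusion $U\subset A$ of rational VOAs is not of this form. It is
described by a condensable algebra $A$ in the modular tensor category (MTC)
$\CC=\Mod{U}$ of $U$-modules \cite{KO, HKL}, and its index is the dimension
$n=d(A)$, which need not be an integer. Dong, Ng, Ren and Xu \cite{DNRX} showed
that $U$ is the invariant subalgebra for an action of the fusion category $\CC_A$
of $A$-modules, and they extended Schur-Weyl duality and the Galois
correspondence to this action. Related descriptions by hypergroups are given in
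\cite{Bi, Rie, GR}. However, $\dim(\CC_A)=\dim(\CC)/n$ is not bounded in terms of
$n$, so Ocneanu rigidity does not limit the number of fusion actions of a given
index. Nor can one pass to a Galois closure as for fields, because there may be
none \cite[Sec.~10.3]{Gal}. This leaves a basic question: do the three facts
above hold for generalized symmetries? We show that in the unitary case each of
them has an analog.

Here are the precise statements. Let $\CC$ be a unitary braided tensor category,
possibly with infinitely many simple objects, and let $A$ be a condensable
algebra in $\CC$. We write $\gen{A}$ for the tensor subcategory generated by $A$,
and $\dep(A)$ for the least $k$ such that every simple object of $\gen{A}$ occurs
in $A^{\ot k}$. For the orbifold inclusion above, $\gen{A}=\Rep(G)$. Thus
$\gen{A}$ takes the place of the Galois group of the missing Galois closure.

Our first main result is the following analog of Cayley's theorem.

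\begin{ThmI}
Let $A$ be a condensable algebra of dimension $n$ in a unitary braided tensor
category. Then
\begin{enumeri}
\item $\dep(A)\le n-1$. Equality holds if and only if $n$ is an integer and
$(\gen{A},A)$ is equivalent to $(\Rep(S_n),\BC^n)$.
\item $\dim\gen{A}\le (en)^n$, where $e=2.718\ldots$
\item If $n$ is an integer, then $\dim\gen{A}$ is an integer dividing $n!$.
\end{enumeri}
\end{ThmI}

Since $n!\ge (n/e)^n$, the bound in (ii) is optimal up to a factor $e^{2n}$.

For permutation groups, (i) rests on the pigeonhole principle: $k$ distinct
points can be extended by a new point in exactly $n-k$ ways. This count makes
sense in any symmetric tensor category (cf.~\cite{De}). It does not carry over
directly to a braided category, because two points can be compared along
different arcs, and the comparisons along crossing arcs need not commute. We
avoid crossings by using only two ways of adding a point, one passing over all
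the old points and one passing under them. On a simple object which first appears
in $A^{\ot k}$, this gives two vectors with Gram matrix
\[
\begin{bmatrix} n-k & -1\\ -1 & n-k\end{bmatrix},
\]
and its positivity is the inequality in (i). The statement is close in spirit to
the nilpotency theorem of Bergman and Isaacs \cite{BI}. Part (ii) uses an
inequality form of the computation with symmetrizers due to Doplicher, Haag and
Roberts \cite{DHR}. That a unitary braiding restricts the growth of tensor powers
goes back to Longo and Roberts \cite{LRo}. Part (iii) adapts an argument of
Blichfeldt \cite{Bl}, with the fusion action of \cite{DNRX} supplying the number
of fixed points.

Theorem I leads to finiteness. Call two condensable algebras $A$ and $A'$,
possibly in different categories, \emph{equivalent} if some braided equivalence
$\gen{A}\to\gen{A'}$ takes $A$ to an algebra isomorphic to $A'$. Let $\II$ be the
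set of dimensions of all condensable algebras in all unitary braided tensor
categories.

\begin{ThmII}
Let $t$ be a real number.
\begin{enumeri}
\item Up to equivalence, there are only finitely many condensable algebras of
dimension at most $t$ in unitary braided tensor categories. In particular,
$\II\cap[1,t]$ is finite.
\item $\II$ is the set of ratios $\dim(\FF)/\dim(\FF_0)$, where $\FF$ is a
unitary fusion category and $\FF_0$ is a fusion subcategory.
\item The index of every finite index inclusion $\nB\subset\nA$ of local
conformal nets lies in $\II$. The subfactors $\nB(I)\subset\nA(I)$ of index at
most $t$ have only finitely many standard invariants.
\end{enumeri}
\end{ThmII}

No rationality is assumed in (iii). The contrast with general subfactors is
sharp. Their indices accumulate at $4$ and fill the interval $[4,\infty)$
\cite{Jo}, and there are infinitely many irreducible standard invariants at index
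$6$ \cite{BH}.

The closest earlier result is due to Carpi, Kawahigashi and Longo \cite{CKL}. They
proved that the only indices of conformal inclusions below $3+\sqrt3$ are $1$,
$2$, $3$, $4\cos^2(\pi/10)$ and $4$. Theorem II shows that this discreteness
persists on the whole real line, and its proof uses no classification of
subfactors. Other finiteness theorems restrict the ambient category, by fixing
its fusion rules \cite{ENO}, its rank \cite{BNRW}, or the Lie algebra from which
it is built \cite{Ga}. Here only the index is restricted.

We now return to vertex operator algebras. Let $U$ be a simple, self-dual,
rational, $C_2$-cofinite VOA of CFT type whose irreducible modules other than $U$
have positive weight. Assume that $\CC=\Mod{U}$ is unitary. By \cite{OAI} this is
the case whenever $U$ is a unitary VOA. Let $A$ be a simple VOA containing $U$ as
a conformal subalgebra of index $n$. The next theorem says that the large
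category $\CC_A$ can be replaced by data of bounded size.

\begin{ThmIII}
There exist a fusion subcategory $\FF$ of $\CC_A$, a simple VOA $W\supset U$, and
finite automorphism groups $H\le G$ of $W$ with the following properties.
\begin{enumeri}
\item $U=W^G$, and $W^H\cong A^{\FF}$ as extensions of $U$.
\item $\dim(\FF)\le e^nn^{n-1}$, and $G$ acts faithfully on the set $G/H$, which
has at most $n$ elements. The triple $(\FF,G,H)$ belongs to a finite list
depending only on $n$.
\item If $\Mod{A}$ has no nontrivial fusion subcategory of dimension at most
$e^nn^{n-1}$, then $H=1$ and $\Mod{W}\simeq Z(\FF)\boxtimes\Mod{A}$.
\end{enumeri}
\end{ThmIII}

Two questions are left open. Our inequalities use the positivity of inner
products, and we do not prove them for non-unitary categories with
Frobenius-Perron dimensions. We also do not determine the best bound in Theorem
I(ii) when $n$ is not an integer.

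\section{Basic notions on unitary tensor categories}

This section fixes notation and collects the known results that will be used.
General references are \cite{EGNO} for tensor categories and \cite{LRo, BKLR} for
the unitary theory.

\subsection{Conventions}
A \emph{unitary braided tensor category} is a rigid $C^*$-tensor category $\CC$
with simple unit $\one$, direct sums and subobjects, together with a unitary
braiding $R$. It is semisimple, and we assume that it is strict. We write
$\CC(X,Y)$ for a morphism space, $[X,Y]$ for its dimension, and $f^\dagger$ for
the adjoint of a morphism $f$. If $x$ is simple, then $\CC(x,Y)$ is a Hilbert
space with $\xi^\dagger\eta=\langle\xi,\eta\rangle\id_x$.

We always use the canonical spherical structure. Its trace $\tr$ is positive and
faithful on each $C^*$-algebra $\CC(X,X)$, and $d(x)=\tr(\id_x)\ge1$ for simple
$x$. The partial trace of $R_{X,X}$ over the second factor is the twist
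$\theta_X$, which is unitary. A fusion subcategory $\EE$ has global dimension
$\dim(\EE)=\sum_{x\in\irr(\EE)}d(x)^2$, and on $\EE$ the function $d$ is the
Frobenius-Perron dimension. The complexified Grothendieck ring $K(\EE)$ contains
the idempotent
\[
e_\EE=\frac{1}{\dim(\EE)}\sum_{y\in\irr(\EE)}d(y)\,y .
\]
The Drinfeld center of a unitary fusion category is a unitary MTC \cite{Mu1}. A
braided fusion category is a full braided subcategory of its center.

Let $\CC$ be a unitary MTC with unnormalized $S$-matrix $S$. The characters of
$K(\CC)$ are $\chi_x(y)=S_{y^*,x}/d(x)$ for $x\in\irr(\CC)$, where
$S_{y^*,x}=\tr(R_{x,y}R_{y,x})$. For a fusion subcategory $\EE$ of $\CC$, we have
by \cite[Sec.~2]{Mu2}
\begin{equation}\label{eq:mueger}
\chi_x(e_\EE)=
\begin{cases}
1 & \text{if $x$ centralizes $\EE$},\\
0 & \text{otherwise}.
\end{cases}
\end{equation}

\subsection{Condensable algebras}
An algebra $(A,m,u)$ in a unitary braided tensor category $\CC$ is
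\emph{condensable} if $[\one,A]=1$, $mR_{A,A}=m$, $\theta_A=\id_A$, and the
composite of $m$ with a nonzero morphism $A\to\one$ is a nondegenerate pairing.
By the main theorem of \cite{CGGH}, a connected algebra with such a pairing is
isomorphic to a Q-system. So we may and will assume that
\begin{equation}\label{eq:frob}
mm^\dagger=\id_A,\qquad
(m\ot\id_A)(\id_A\ot m^\dagger)=m^\dagger m=(\id_A\ot m)(m^\dagger\ot\id_A).
\end{equation}
Taking adjoints in the commutativity condition gives
\begin{equation}\label{eq:comm}
mR_{A,A}^{\pm1}=m,\qquad R_{A,A}^{\pm1}m^\dagger=m^\dagger .
\end{equation}
The morphisms $r=m^\dagger u$ and $r^\dagger$ exhibit $A$ as its own dual. The
formula for the dimension in a ribbon category then gives
\begin{equation}\label{eq:unit}
n=d(A)=r^\dagger R_{A,A}(\theta_A\ot\id_A)r=r^\dagger r=u^\dagger u .
\end{equation}
Conversely, a connected commutative Q-system has trivial twist \cite{BKLR}, and so
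it is condensable. In particular, connected \'etale algebras in unitary braided
fusion categories are condensable.

We abbreviate $A^{\ot p}$ to $A^p$, with $A^0=\one$. As $\one$ is a summand of $A$,
the object $A^p$ is a summand of $A^{p+1}$. As $A$ is self-dual, the simple
objects of $\gen{A}$ are exactly the simple summands of the powers of $A$.

\begin{defn}
A simple object $x$ is \emph{new at level} $k\ge1$ if $[x,A^k]\ne0$ and
$[x,A^{k-1}]=0$.
\end{defn}

Thus $\dep(A)$ is the supremum of the levels at which new objects appear, and it
is $0$ if $A=\one$.

\subsection{The fusion action}\label{ss:action}
Let $\CC$ be a unitary MTC. We write $\CC_A$ for the fusion category of right
$A$-modules, $d_A=d/n$ for its dimension function, $\CC_A^0$ for the subcategory
of local modules, and $\alpha(y)=y\ot A$ for the induced module. The fusion action
of \cite{DNRX} is an algebra homomorphism $\rho:K(\CC_A)\to\CC(A,A)$. We need two
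of its properties, from \cite[Prop.~3.7]{DNRX} and the proof of
\cite[Thm.~4.1]{DNRX}.
\begin{enumerate}[label={\rm(A\arabic*)}, leftmargin=30pt]
\item For $Y\in\irr(\CC_A)$, we have $\rho(Y)=d_A(Y)\id_A$ if $Y$ is local, and
$\tr\rho(Y)=0$ otherwise.
\item For $x,y\in\irr(\CC)$, the morphism $\rho(\alpha(y))$ acts on the
$x$-isotypic component of $A$ as the scalar $\chi_x(y)$.
\end{enumerate}
For a fusion subcategory $\FF$ of $\CC_A$, the invariant subobject $A^\FF$ is the
largest subobject on which each $\rho(Y)$, $Y\in\FF$, acts as $d_A(Y)$. It is the
image of $\rho(e_\FF)$. By (A1) it does not change if we adjoin $\CC_A^0$ to
$\FF$. Hence it is a condensable subalgebra of $A$ by \cite[Thm.~II]{DNRX}.

\section{The depth of a condensable algebra}\label{s:depth}

In this section $A$ is a condensable algebra of dimension $n$ in a unitary braided
tensor category $\CC$. We prove the inequality in Theorem I(i).

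\subsection{Multiplication over and under the other factors}
On any power of $A$, let $\s_i$ denote $R_{A,A}$ applied to the factors $i,i+1$,
and let $m_i$ denote $m$ applied to these factors. For $1\le j\le p$, define
\[
\mu^{\pm}_{p,j}=m_j\,\s_{j+1}^{\pm1}\s_{j+2}^{\pm1}\cdots\s_p^{\pm1}
\;:\;A^{p+1}\to A^p .
\]
This morphism carries the last factor to the left, either over or under the
intermediate factors, and multiplies it into the $j$-th factor. By definition,
\begin{equation}\label{eq:rec}
\mu^\pm_{p,p}=m_p,\qquad
\mu^{\pm}_{p,j}=(\mu^\pm_{p-1,j}\ot\id_A)\,\s_p^{\pm1}\quad\text{for }j<p .
\end{equation}

We first compare two of these morphisms with the same sign.

\begin{lem}\label{l:same}
Fix a sign and omit it from the notation. Then
\begin{enumeri}
\item $\mu_{p,j}(\id\ot u)=\id$ and $\mu_{p,j}\mu_{p,j}^\dagger=\id$.
\item If $i\ne j$, then $\mu_{p,i}\mu_{p,j}^\dagger$ factors through $A^{p-1}$.
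\end{enumeri}
\end{lem}

\begin{proof}
Part (i) follows from the unit axiom, the naturality and unitarity of $R$, and
$mm^\dagger=\id_A$.

For (ii), reversing the braiding interchanges the signs and preserves
\eqref{eq:comm}. So we may take the sign to be $+$. By taking adjoints we may
assume $i<j$. If $j<p$, then \eqref{eq:rec} gives
$\mu_{p,i}\mu_{p,j}^\dagger=\mu_{p-1,i}\mu_{p-1,j}^\dagger\ot\id_A$. So we may also
assume $p=j$. Put $Z=A^{j-i-1}$. By \eqref{eq:rec} and \eqref{eq:comm},
\[
\mu_{j,i}\mu_{j,j}^\dagger=(\mu_{j-1,i}\ot\id_A)\,m_j^\dagger=\id_{A^{i-1}}\ot c,
\]
where $c$ is the endomorphism of $A\ot Z\ot A$ given by
\[
c=(m\ot\id_Z\ot\id_A)(\id_A\ot R_{Z,A}\ot\id_A)(\id_A\ot\id_Z\ot m^\dagger).
\]
The hexagon axiom and the naturality of $R_{Z,-}$ give
\[
(R_{Z,A}\ot\id_A)(\id_Z\ot m^\dagger)
=(\id_A\ot R_{Z,A}^{-1})(m^\dagger\ot\id_Z)R_{Z,A}.
\]
Substituting this and using \eqref{eq:frob}, we obtain
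\[
c=(\id_A\ot R_{Z,A}^{-1})(m^\dagger m\ot\id_Z)(\id_A\ot R_{Z,A}).
\]
Thus $c$ factors through $A\ot Z$, as required.
\end{proof}

For opposite signs there is an exact commutation relation.

\begin{lem}\label{l:opp}
For $1\le i,j\le p$,
\[
\mu^-_{p+1,i}\big((\mu^+_{p,j})^\dagger\ot\id_A\big)
=(\mu^+_{p,j})^\dagger\,\mu^-_{p,i}.
\]
\end{lem}

\begin{proof}
Write $(p,i)$ for the object $A^p$ together with the morphism $\mu^-_{p,i}$, and
call its $i$-th factor \emph{marked}. Say that $f:(p,i)\to(p',i')$ is
\emph{linear} if $\mu^-_{p',i'}(f\ot\id_A)=f\mu^-_{p,i}$. Composites of linear
morphisms are linear, and the following morphisms are linear.
\begin{enumerate}[label={\rm(\alph*)}, leftmargin=24pt]
\item Any morphism $h\ot\id_A\ot h'$, where $\id_A$ acts on the marked factor.
This is the naturality of $R^{-1}_{A,-}$ applied to $h'$.
\item The morphism $\s_i^{-1}:(p,i+1)\to(p,i)$. This follows from
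$m_i\s_{i+1}^{-1}\s_i^{-1}=\s_i^{-1}m_{i+1}$, which is the naturality of
$R^{-1}_{-,A}$ applied to $m$.
\item The morphism $m_i^\dagger:(p,i)\to(p+1,i)$. Indeed, $m_i^\dagger$ is linear
as a morphism to $(p+1,i+1)$ by \eqref{eq:frob}. Now apply (b) and
$\s_i^{-1}m_i^\dagger=m_i^\dagger$.
\end{enumerate}
We must show that
\[
(\mu^+_{p,j})^\dagger=\s_p^{-1}\cdots\s_{j+1}^{-1}m_j^\dagger:(p,i)\to(p+1,i)
\]
is linear. If $j>i$, it is of type (a). If $j=i$, then $m_i^\dagger$ is of type (c)
and the remaining factors are of type (a). If $j<i$, then $m_j^\dagger$ and the
factors $\s_l^{-1}$ with $j<l<i$ are of type (a), and they lead to $(p+1,i+1)$.
The next factor $\s_i^{-1}$ is of type (b), and the remaining ones are of
type (a).
\end{proof}

\subsection{A braided pigeonhole principle}
Fix $k\ge1$. Put $s=\id_{A^k}\ot u$ and $\mu_j^\pm=\mu^\pm_{k,j}$, and define
\[
\Phi_\pm=s-\sum_{j=1}^k(\mu_j^\pm)^\dagger\;:\;A^k\to A^{k+1}.
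\]
When $A$ is the algebra of functions on a finite set, both morphisms send a tuple
of distinct points to the sum of its extensions by a new point.

For endomorphisms of $A^k$, write $f\equiv g$ if $f-g$ is a linear combination of
morphisms which factor through $A^{k-1}$.

\begin{prop}\label{p:gram}
We have
\[
\Phi_+^\dagger\Phi_+\equiv\Phi_-^\dagger\Phi_-\equiv(n-k)\id
\qquad\text{and}\qquad
\Phi_-^\dagger\,\s_k\,\Phi_+\equiv-\id .
\]
\end{prop}

\begin{proof}
By \eqref{eq:unit}, $s^\dagger s=n\id$. Lemma \ref{l:same} therefore gives
$\Phi_\pm^\dagger\Phi_\pm\equiv(n-2k+k)\id$.

For the second assertion, expand
\[
\Phi_-^\dagger\s_k\Phi_+
=s^\dagger\s_ks-\sum_j s^\dagger\s_k(\mu_j^+)^\dagger-\sum_i\mu_i^-\s_ks
+\sum_{i,j}\mu_i^-\s_k(\mu_j^+)^\dagger .
\]
By \eqref{eq:rec} and \eqref{eq:comm}, for $i,j<k$ we have
\begin{align*}
\s_k(\mu_j^+)^\dagger&=(\mu^+_{k-1,j})^\dagger\ot\id_A, &
\s_k(\mu_k^+)^\dagger&=m_k^\dagger,\\
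\mu_i^-\s_k&=\mu^-_{k-1,i}\ot\id_A, &
\mu_k^-\s_k&=m_k .
\end{align*}
We treat the four parts of the expansion in turn.

The first is $\id_{A^{k-1}}\ot uu^\dagger\equiv0$.

In the second, the term with $j<k$ is
$(\mu^+_{k-1,j})^\dagger\ot u^\dagger\equiv0$, and the term with $j=k$ is $\id$.

In the third, the term with $i<k$ is $\mu^-_{k-1,i}\ot u\equiv0$, and the term
with $i=k$ is $\id$.

In the fourth, a term with $i,j<k$ equals
\[
\mu^-_{k,i}\big((\mu^+_{k-1,j})^\dagger\ot\id_A\big)
=(\mu^+_{k-1,j})^\dagger\mu^-_{k-1,i}\equiv0
\]
by Lemma \ref{l:opp}. A term with $j<i=k$ equals $\mu_k^+(\mu_j^+)^\dagger$, and a
term with $i<j=k$ equals $\mu_i^-(\mu_k^-)^\dagger$. Both are $\equiv0$ by Lemma
\ref{l:same}(ii). The term with $i=j=k$ is $\id$.

The total is $(0-1-1+1)\id=-\id$.
\end{proof}

\begin{thm}\label{t:depth}
If $x$ is new at level $k$, then $k\le n-1$. If moreover $k=n-1$, then
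\begin{equation}\label{eq:equality}
\s_k\Phi_+\xi=-\Phi_-\xi\qquad\text{for all }\xi\in\CC(x,A^k).
\end{equation}
In particular, $\dep(A)\le n-1$ and $\gen{A}$ is a fusion category.
\end{thm}

\begin{proof}
Let $\xi\in\CC(x,A^k)$ be a unit vector. Since $\CC(x,A^{k-1})=0$, we have
$f\xi=g\xi$ whenever $f\equiv g$. By Proposition \ref{p:gram}, the vectors
$\eta_+=\s_k\Phi_+\xi$ and $\eta_-=\Phi_-\xi$ of $\CC(x,A^{k+1})$ satisfy
\[
\|\eta_+\|^2=\|\eta_-\|^2=n-k,\qquad\langle\eta_-,\eta_+\rangle=-1 .
\]
Hence $\|\eta_++\eta_-\|^2=2(n-k-1)$. This proves the inequality and
\eqref{eq:equality}. All simple objects of $\gen{A}$ therefore occur in the single
object $A^{\lfloor n\rfloor-1}$, so there are finitely many of them.
\end{proof}

\section{Cayley's theorem for condensable algebras}

We keep the notation of Section \ref{s:depth} and complete the proof of
Theorem I.

\subsection{Growth of tensor powers}
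The following lemma bounds the braided symmetric and exterior powers of an
object. For a symmetric braiding it is an equality, which is the computation of
\cite{DHR}.

\begin{lem}\label{l:sym}
Let $Y$ be an object of a unitary braided tensor category with $\theta_Y=\id_Y$,
and let $\e=\pm1$. Let $p_k$ be the projection onto the largest subobject of
$Y^{\ot k}$ on which all the elementary braidings $\s_1,\dots,\s_{k-1}$ act as
$\e$. Then $p_1=\id_Y$, and for $k\ge2$,
\[
\tr(p_k)\le\frac{d(Y)+\e(k-1)}{k}\,\tr(p_{k-1}).
\]
\end{lem}

\begin{proof}
The unitaries $\tau_i=\e\s_i$ satisfy the braid relations, and $p_k$ is the kernel
projection of $\sum_{i<k}(2-\tau_i-\tau_i^\dagger)$. Put $P=p_{k-1}\ot\id_Y$. Then
$p_k\le P$, and $\tau_iP=P\tau_i=P$ for $i\le k-2$. Define
\[
b_j=\tau_j\tau_{j+1}\cdots\tau_{k-1}\quad(1\le j<k),\qquad b_k=\id,\qquad
T=\sum_{j=1}^kb_jP .
\]
Since $p_kT=kp_k$, we have $T^\dagger T\ge T^\dagger p_kT=k^2p_k$.

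The braid relations give $b_i\tau_l=\tau_{l+1}b_i$ for $i\le l\le k-2$. So for
$i<j$,
\[
b_j^{-1}b_i=b_i\,(\tau_{j-1}\cdots\tau_{k-2})^{-1},
\qquad\text{and hence}\qquad
Pb_j^{-1}b_iP=P\tau_{k-1}P .
\]
Taking the partial trace over the last factor and using $\theta_Y=\id_Y$, we find
$\tr(P\tau_{k-1}P)=\e\tr(p_{k-1})$. The terms of $T^\dagger T$ with $i>j$ are the
adjoints of those with $i<j$, and each term with $i=j$ has trace
$d(Y)\tr(p_{k-1})$. Therefore
\[
k^2\tr(p_k)\le\tr(T^\dagger T)=\big(k\,d(Y)+\e k(k-1)\big)\tr(p_{k-1}).\qedhere
\]
\end{proof}

\begin{prop}\label{p:growth}
For every $k\ge1$,
\[
\sum_{x\in\irr(\CC),\ [x,A^k]\ne0}d(x)^2\;\le\;\prod_{j=1}^k\frac{n^2+j-1}{j}.
\]
\end{prop}

\begin{proof}
Let $\overline{\CC}$ be the complex conjugate of $\CC$. It has the same objects,
morphisms and braiding as $\CC$, with scalars acting through complex conjugation.
Then $\CC\boxtimes\overline{\CC}$ is a unitary braided tensor category. Its object
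$Y=A\boxtimes A$ has dimension $n^2$ and trivial twist. By Lemma \ref{l:sym} with
$\e=1$, the number $\tr(p_k)$ is at most the right side of the asserted inequality.

Let $x$ be a simple summand of $A^k$. The braid group acts unitarily on the nonzero
Hilbert space $V=\CC(x,A^k)$. The space of morphisms from $x\boxtimes x$ to
$Y^{\ot k}$ is $V\ot\overline{V}$ with the diagonal action, so it contains a
nonzero invariant vector. Hence $x\boxtimes x$ occurs in the image of $p_k$. These
objects are simple and pairwise nonisomorphic, and $d(x\boxtimes x)=d(x)^2$. So
$\tr(p_k)$ is at least the left side.
\end{proof}

\begin{proof}[Proof of Theorem {\rm I(ii)}]
Put $k=\lfloor n\rfloor-1$. If $n<2$, then $A=\one$ by Theorem \ref{t:depth}, and
there is nothing to prove. If $n\ge2$, then Theorem \ref{t:depth} and Proposition
\ref{p:growth} give
\[
\dim\gen{A}\le n^k\cdot\frac{n^k}{k!}\cdot\prod_{j=1}^k\Big(1+\frac{j-1}{n^2}\Big)
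\le n^{n-1}\cdot e^n\cdot e^{1/2}\le(en)^n .\qedhere
\]
\end{proof}

\subsection{The extremal case}
We begin with the standard description of the algebras that come from groups.

\begin{lem}\label{l:group}
Let $B$ be a condensable algebra in $\CC$ with $R_{B,B}^2=\id$. Then
$(\gen{B},B)$ is equivalent to $(\Rep(G),\Fun(G/H))$ for a finite group $G$ acting
faithfully on a set $G/H$ with $d(B)$ elements.
\end{lem}

\begin{proof}
The category $\gen{B}$ is symmetric, and it is a fusion category by Theorem
\ref{t:depth}. Its twist is multiplicative, hence trivial. So
$\gen{B}\simeq\Rep(G)$ for a finite group $G$ by \cite{DR}. The algebra $B$ becomes
a commutative semisimple $G$-algebra whose invariants are the scalars, that is,
$\Fun(G/H)$ for some $H$. The action is faithful because $B$ generates $\Rep(G)$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm I(i)}]
The inequality is Theorem \ref{t:depth}. For the equality case we may assume
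$n\ge2$. Any tuple of $n-2$ points of $\{1,\dots,n\}$ is fixed by a transposition.
So the sign representation of $S_n$ does not occur in $(\BC^n)^{\ot(n-2)}$, and
equality holds for $(\Rep(S_n),\BC^n)$.

Conversely, suppose that $x$ is new at level $k=n-1$. Write $A=\one\oplus X$, so
that $d(X)=k$ and $\theta_X=\id_X$. We claim that $R_{X,X}^2=\id$. If $k=1$, then
$X$ is invertible and $R_{X,X}$ is the scalar $\theta_X=1$. So let $k\ge2$.

Let $\kappa_i$ denote $u^\dagger$ applied to the $i$-th factor, and let
$\xi\in\CC(x,A^k)$. As $x$ is new, $\kappa_i\xi=0$ for all $i$. Thus $\xi$ takes
values in $X^{\ot k}$. By naturality, $\kappa_{k-1}s$ and
$\kappa_{k-1}(\mu_j^\pm)^\dagger$ for $j\ne k-1$ factor through
$\kappa_{k-1}:A^k\to A^{k-1}$. On the other hand,
$\kappa_{k-1}(\mu^\pm_{k-1})^\dagger=\s_{k-1}^{\mp1}$. Therefore
\[
\kappa_{k-1}\Phi_\pm\xi=-\s_{k-1}^{\mp1}\xi .
\]
Apply $\kappa_{k-1}$ to \eqref{eq:equality} and use
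$\kappa_{k-1}\s_k=\s_{k-1}\kappa_{k-1}$. The result is $\s_{k-1}\xi=-\xi$. This
holds for all $\xi$, and the generators of the braid group are conjugate. So every
$\s_i$ acts as $-1$ on $\CC(x,A^k)$.

Now apply Lemma \ref{l:sym} to $X$ with $\e=-1$. We have shown that $x$ occurs in
the image of $p_k$, whence
\[
1\le\tr(p_k)\le\tr(p_2)\prod_{j=3}^k\frac{k-j+1}{j}=\frac{2\tr(p_2)}{k(k-1)} .
\]
The positive morphism $h=(2-R_{X,X}-R_{X,X}^\dagger)/4$ satisfies $h\ge p_2$ and
$\tr(h)=k(k-1)/2$. Hence $h=p_2$. This means that the spectrum of $R_{X,X}$ lies
in $\{\pm1\}$, and the claim follows.

Thus $R_{A,A}^2=\id$. By Lemma \ref{l:group}, $(\gen{A},A)$ is equivalent to
$(\Rep(G),\BC^n)$ for a subgroup $G$ of $S_n$. If $G\ne S_n$, then some
transposition is not in $G$, and its $n-2$ fixed points form a tuple with trivial
stabilizer in $G$. Then $A^{n-2}$ contains the regular representation, contrary to
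the choice of $x$. So $G=S_n$.
\end{proof}

\subsection{Integral index}
For a permutation group, the values of the permutation character count fixed
points. The fusion action provides a substitute for this fact.

\begin{proof}[Proof of Theorem {\rm I(iii)}]
Put $\EE=\gen{A}$. For each $k$ we have $\sum_x[x,A^k]\,d(x)=n^k\in\BZ$. Each
$d(x)$ is an algebraic integer which is at least as large as the absolute value of
any of its Galois conjugates. Applying a Galois automorphism to the sum shows that
each $d(x)$ which occurs in it is fixed. So all objects of $\EE$ have integral
dimension. The same is true of $Z(\EE)$, since the forgetful functor preserves
dimensions. We replace $\CC$ by the unitary MTC $Z(\EE)$.

Let $x\in\irr(\CC)$, and let $L_x$ be the sum of the local submodules of
$\alpha(x)$. Computing the trace of $\rho(\alpha(x))$ by (A2) and by (A1), we get
\[
d(x)\chi_x(A)=\sum_{y\in\irr(\CC)}[y,A]\,S_{y^*,x}
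=\tr\rho(\alpha(x))=n\,d_A(L_x)=d(L_x).
\]
Since $L_x\subset x\ot A$, the algebraic integer $\chi_x(A)$ is a rational number
in $[0,n]$. So it belongs to $\{0,1,\dots,n\}$. Moreover, $d(x)\chi_x(A)$ is the
trace of the unitary $R_{x,A}R_{A,x}$. Hence $\chi_x(A)=n$ if and only if $x$
centralizes $A$, that is, if and only if $x$ centralizes $\EE$. By
\eqref{eq:mueger}, every character of the commutative semisimple algebra $K(\CC)$
takes the same value on the two sides of
\[
A(A-1)\cdots(A-n+1)=n!\,e_\EE .
\]
So this identity holds in $K(\CC)$. The coefficient of $\one$ is an integer on the
left and is $n!/\dim(\EE)$ on the right.
\end{proof}

\section{Finiteness and the set of indices}

In this section we deduce Theorem II. We use Ocneanu rigidity in the following
form (see \cite[Sec.~2]{ENO} and \cite[Sec.~9.1, Prop.~3.4.6]{EGNO}). Up to
equivalence, there are finitely many fusion categories with a given Grothendieck
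ring. Each of them has finitely many braidings and finitely many indecomposable
semisimple module categories.

\begin{proof}[Proof of Theorem {\rm II}]
We may assume $t\ge1$.

(i) Let $d(A)\le t$ and $\EE=\gen{A}$. By Theorem I, $\dim(\EE)\le N:=(et)^t$. So
$\EE$ has at most $N$ simple objects, and its fusion coefficients satisfy
$[z,x\ot y]\le d(x)d(y)\le N$. This leaves finitely many Grothendieck rings, and
hence finitely many braided fusion categories $\EE$.

Fix one of them. The algebra $A$ is connected and separable. So $\EE_A$ is an
indecomposable semisimple module category over $\EE$, and $A$ is the internal
endomorphism algebra of a simple object of $\EE_A$. There are finitely many such
module categories, and each has finitely many simple objects. This proves (i).

(ii) Let $\FF_0\subset\FF$ be unitary fusion categories. By
\cite[Thm.~4.10]{DMNO}, the unitary MTC $Z(\FF)$ contains a connected \'etale
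algebra of dimension $\dim(\FF)/\dim(\FF_0)$. So this ratio lies in $\II$.

Conversely, let $A$ be a condensable algebra of dimension $n$. Since $\gen{A}$ is a
fusion category, we may regard $A$ as an algebra in $\CC=Z(\gen{A})$. The fusion
category $\CC_A$ is unitary because $A$ is a Q-system. We have
$\dim(\CC_A)=\dim(\CC)/n$ and $\dim(\CC_A^0)=\dim(\CC)/n^2$ by \cite{KO, DMNO}, and
the ratio of these numbers is $n$.

(iii) Let $\nB\subset\nA$ be an inclusion of local conformal nets of finite index
$n$. The DHR endomorphisms of $\nB$ with finite dimension, localized in an interval
$I$, form a unitary braided tensor category. It is a full subcategory of the
category of endomorphisms of the factor $\nB(I)$ \cite{GL}. By \cite{LR}, the dual
canonical endomorphism of $\nB(I)\subset\nA(I)$ is a commutative Q-system $A$ of
dimension $n$ in this category. It is connected by the uniqueness of the vacuum.
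So $A$ is condensable and $n\in\II$.

The standard invariant of $\nB(I)\subset\nA(I)$ is determined by the unitary
tensor category $\gen{A}$ and the Q-system $A$ in it. For $n\le t$, part (i) leaves
finitely many fusion categories $\gen{A}$ and finitely many objects $A$. A fusion
category has at most one unitary structure up to unitary equivalence \cite{Re}, and
an object carries finitely many irreducible Q-system structures up to unitary
equivalence \cite{IK}. This proves (iii).
\end{proof}

\begin{rmk}
Every element of $\II$ is a cyclotomic integer, being the dimension of an object in
a fusion category \cite{ENO}. Theorem II(i) also gives finiteness for every
invariant of the pair $(\gen{A},A)$. For instance, only finitely many lattices
occur in the Galois correspondence of \cite{DNRX} for unitary MTCs at bounded
index.
\end{rmk}

\begin{cor}
Let $\CC$ be a unitary MTC whose only fusion subcategories are $\Vect$ and $\CC$.
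If $\CC$ has a condensable algebra of dimension $n>1$, then $\dim(\CC)\le(en)^n$.
In particular, only finitely many such categories have a nontrivial condensable
algebra of dimension at most $t$.
\end{cor}

\begin{proof}
Such an algebra generates $\CC$, so Theorems I and II apply.
\end{proof}

\section{Fusion actions of bounded size}

We now combine Theorem I with the fusion action of Subsection \ref{ss:action}.
Theorem III is a translation of the following categorical statement.

\begin{thm}\label{t:structure}
Let $A$ be a condensable algebra of dimension $n$ in a unitary MTC $\CC$. Put
$\EE=\gen{A}$, $\FF=\EE_A$ and $B=A^\FF$. Let $\EE'$ be the subcategory of objects
of $\EE$ which centralize $\EE$. Then
\begin{enumeri}
\item $\dim(\FF)\le e^nn^{n-1}$.
\item $B$ is the largest subobject of $A$ which lies in $\EE'$.
\item $(\gen{B},B)$ is equivalent to $(\Rep(G),\Fun(G/H))$, where $G$ acts
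faithfully on $G/H$ and $[G:H]\le n$.
\item If $\FF\cap\CC_A^0=\Vect$, then $H=1$ and
$\CC_B^0\simeq Z(\FF)\boxtimes\CC_A^0$.
\end{enumeri}
\end{thm}

\begin{proof}
(i) We have $\dim(\FF)=\dim(\EE)/n$ by \cite[Lem.~3.11]{DMNO}. Now apply Theorem
I(ii).

(ii) The tensor functor $\alpha:\EE\to\FF$ is surjective, so $\alpha(e_\EE)=e_\FF$
by \cite[Sec.~6.2]{EGNO}. By (A2), the idempotent $\rho(e_\FF)$ acts on the
$x$-isotypic component of $A$ as $\chi_x(e_\EE)$. By \eqref{eq:mueger}, its image
is the sum of the components with $x\in\EE'$.

(iii) The subalgebra $B$ is condensable, and $R_{B,B}^2=\id$ by (ii). So Lemma
\ref{l:group} applies.

(iv) Let $x\in\irr(\EE')$. Since $x$ centralizes $A$, the module $\alpha(x)$ is
local. It also lies in $\FF$, so it is a multiple of the unit object $A$. Hence
$[x,A]=d(x)$. By (ii), it follows that $\gen{B}=\EE'$ and
$d(B)=\dim(\EE')=|G|$. So $H=1$, and $B$ is the regular algebra of $\EE'$.

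Every object of $\EE$ centralizes $B$, so $\EE_B$ is a subcategory of $\CC_B^0$. It
is the modularization of $\EE$, and therefore it is modular \cite{Br}. By
\cite[Thm.~4.2]{Mu2}, $\CC_B^0\simeq\EE_B\boxtimes\DD$ for some MTC $\DD$. Now $A$
is a connected \'etale algebra in $\EE_B$. Its category of modules there is $\FF$,
and its category of local modules is $\FF\cap\CC_A^0=\Vect$. Thus
$\EE_B\simeq Z(\FF)$ by \cite[Cor.~3.30]{DMNO}, and
$\CC_A^0=(\CC_B^0)_A^0\simeq\DD$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm III}]
By \cite{HKL}, simple conformal extensions of $U$ correspond to condensable
algebras in $\CC=\Mod{U}$, and their modules correspond to local modules. Apply
Theorem \ref{t:structure} to $A$. Let $W$ be the extension given by the regular
algebra $\Fun(G)$ in $\Rep(G)\simeq\gen{B}$. The group $G$ acts faithfully on this
algebra by right translations. The invariants of $G$ and $H$ are $\one$ and
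$\Fun(G/H)\cong A^\FF$. This proves (i).

The bounds in (ii) are Theorem \ref{t:structure}(i) and (iii). The list of triples
is finite because $G$ embeds in $S_{\lfloor n\rfloor}$ and $\FF$ is determined by
the pair $(\gen{A},A)$.

Finally, $\FF\cap\CC_A^0$ is a fusion subcategory of $\Mod{A}$ of dimension at most
$e^nn^{n-1}$. Under the hypothesis of (iii) it is trivial, and Theorem
\ref{t:structure}(iv) applies.
\end{proof}

\section{Examples}

We illustrate the results with orbifolds and conformal embeddings, and we show
that commutativity cannot be dropped.

\subsection{Permutation orbifolds}
Let $V$ be a nontrivial simple VOA and $W=V^{\ot n}$. The inclusion
$W^{S_n}\subset W^{S_{n-1}}$ corresponds to the algebra $\BC^n$ in $\Rep(S_n)$, and
the same is true for conformal nets. Its depth is $n-1$ and $\dim\gen{A}=n!$. So
parts (i) and (iii) of Theorem I are sharp for conformal inclusions.

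\subsection{Conformal embeddings}
For $(G_2)_1\ot(F_4)_1\subset(E_8)_1$, the category $\CC$ is the product of the
Fibonacci category and its reverse, and $A=\one\oplus(\tau\boxtimes\tau)$. Here
$n=(5+\sqrt5)/2$. The objects $\tau\boxtimes\one$ and $\one\boxtimes\tau$ are new
at level $2$, and $\dim\gen{A}=n^2$.

For $SU(2)_{10}\subset SO(5)_1$, we have $A=V_0\oplus V_6$ and $n=3+\sqrt3$. Since
\[
V_6\ot V_6=V_0\oplus V_2\oplus V_4\oplus V_6\oplus V_8
\qquad\text{and}\qquad V_{10}\subset V_4\ot V_6,
\]
the object $V_{10}$ is new at level $3$.

In both cases $\dep(A)=\lfloor n\rfloor-1$, the largest value allowed by
Theorem I.

\subsection{Lattice orbifolds of type \texorpdfstring{$A_l$}{A}}
Let $L$ be the root lattice of type $A_l$ with $l$ even. Let $K$ be its orthogonal
complement in an even unimodular lattice $E$ as in \cite[Sec.~7.2]{DNRX}. Take
$U=V_L^+\ot V_K^+$ and $A=V_E$, so that $n=4(l+1)$.

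The decomposition and fusion rules given there show that the simple objects of
$\gen{A}$ are the products of modules of $V_L^+$ and $V_K^+$ which both come from
untwisted sectors. Hence $\dim\gen{A}=4(l+1)^2$, and $\EE'$ consists of sums of the
four modules $V_L^\pm\ot V_K^\pm$. Theorem III gives
\[
W=A^\FF=V_L\ot V_K,\qquad G=\BZ_2\times\BZ_2,\qquad H=1,\qquad\dim(\FF)=l+1 .
\]
So the theorem recovers the description of $U$ as an iterated orbifold of $V_E$.

\subsection{Noncommutative algebras}
In the unitary MTC of $SU(2)_k$, the object $V_1\ot V_1$ is a connected Q-system of
dimension $4\cos^2(\pi/(k+2))<4$. Its depth is $\lfloor k/2\rfloor$, and these
dimensions accumulate at $4$. Thus Theorems I and II fail for noncommutative
algebras, even when the ambient category is modular.

\end{document}
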